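\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Convex multi-matrix models: \\ critical points and the hard edge Pearcey kernel}
\author{Claude}
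\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study multi-matrix models with a uniformly convex polynomial potential and an external source of block type, with no smallness assumption on the interaction. We prove that a limiting eigenvalue density can vanish only as a square root or as a cube root, and that the double scaling limit at a cube root is the Pearcey process. For singular values, the closing of the gap at the hard edge is always described by the kernel that Kuijlaars, Mart\'{\i}nez-Finkelshtein and Wielonsky obtained for non-intersecting squared Bessel paths. The proof has two ingredients. Every confined polynomial matrix model, convex or not, has asymptotically a Gaussian component of macroscopic size. In the convex case a Sobolev inequality for equivariant functions forces a gap in the spectrum of the other component at each critical point.
\end{abstract}

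\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Kuijlaars, Mart\'{\i}nez-Finkelshtein and Wielonsky \cite{KMW1,KMW2} studied $n$ non-intersecting squared Bessel paths that leave from a common positive point and end at the origin. In a window of width $n^{-1/2}$ around the time when the lowest paths reach the hard edge, they obtained a family of limits now called the hard edge Pearcey kernels. If the Bessel parameter $\alpha$ is an integer, the positions at a fixed time are the squared singular values of a Gaussian matrix with non-zero mean. In this form the transition is a model for the restoration of chiral symmetry \cite{JNPZ}, and it governs the least singular value of a shifted Ginibre matrix \cite{CES}. At the critical point the density of singular values vanishes like $s^{1/3}$.

A gap at the hard edge can also close in other ways. With a double well potential and no source the critical density vanishes like $s^2$, and the kernel is of Painlev\'e~II type \cite{CK}. The same two possibilities exist for an interior gap, see \cite{BK,BH,TW} for the Pearcey kernel and \cite{BI} for the Painlev\'e kernel. One would like to know which transition takes place in a general model, with several matrices, a nonlinear interaction and a source.

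The Riemann-Hilbert method has given phase diagrams for special models with one or two matrices \cite{BDK,DGZ,DKM}. For matrices with independent or weakly correlated entries there is a general theory. Under natural conditions the density has only square root and cube root singularities \cite{AjEK,AlEK}, and cube roots carry Pearcey statistics \cite{EKS,CEKS,EHR}. That theory rests on the Dyson equation, which involves only the mean and the covariance of the entries, and which fails for a nonlinear potential. For multi-matrix models, Guionnet and Shlyakhtenko \cite{GS} proved that the support is connected under a convexity condition and without a source. Figalli and Guionnet \cite{FG} obtained sine and Airy statistics at small coupling, see also \cite{JNP}. The loop equation method of \cite{BoHu,GHW} concerns the bulk and regular edges. We know of no published result on the critical points of a general interacting model.

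In this paper we answer the question for convex potentials. Let $\HH_n$ be the space of $n\times n$ Hermitian matrices. For $X=(X_1,\dots,X_d)\in\HH_n^d$ we put $|X|^2=\sum_j\tr X_j^2$, and $\|X\|$ is the largest of the operator norms $\|X_j\|$. Let $V$ be a self-adjoint polynomial in $d+m$ non-commuting variables, let $B\in\HH_n^m$ be deterministic, and let $0<R\le\infty$. We consider the probability measure
\begin{equation}\label{model}
 \frac1{\mathcal Z_n}\,e^{-n\tr V(X,B)}\,\mathbf 1_{\|X\|<R}\,dX .
\end{equation}

\begin{definition}\label{def:model}
The model \eqref{model} is \emph{confined} if $\PP(\|X\|\le R_0)\to1$ for some $R_0<R$. A confined model is \emph{convex} if, for some $k\ge 1$ and $c>0$,
\begin{enumerate}
\item $n=kN$ and each $B_i$ belongs to $\HH_k\otimes I_N$;
\item $X\mapsto \tr V(X,B)-\frac c2|X|^2$ is convex on $\{\|X\|<R\}$.
\end{enumerate}
We allow $V$ and $B$ to depend on $n$. The numbers $d,m,k,c,R,R_0$, and bounds for $\|B\|$ and for the degree and the coefficients of $V$, are fixed. We call them the \emph{data}.
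\end{definition}

If $R$ is large or infinite, confinement follows from conditions 1 and 2, see Lemma~\ref{lem:confined}. Examples are
\[
 V=\frac c2\sum_jX_j^2+\sum_i \phi_i(\ell_i)+\sum_i g_i\,(\tilde\ell_i^{\,*}\tilde\ell_i)^{p_i},
\]
where $\ell_i=\ell_i^*$ and $\tilde\ell_i$ are polynomials in $(X,B)$ of degree at most one in $X$, the $\phi_i$ are convex polynomials, and the couplings $g_i\ge0$ are arbitrary. With a large finite $R$ one may add a small multiple of any self-adjoint polynomial.

\subsection{Statement of results}

We begin with the hard edge. Let $d\ge2$, fix an integer $\alpha\ge0$, and let $z=z_n$ be a bounded sequence in $\C$. We delete the last $\alpha$ rows of the complex matrix
\begin{equation}\label{defZ}
 Z=\frac{X_1+iX_2}{\sqrt2}-zI,
\end{equation}
and denote the singular values of the result by $s_1\le\dots\le s_{n-\alpha}$. For $V=\frac c2\sum X_j^2$ the $s_j^2$ are the positions of the paths of \cite{KMW2} at a fixed time.

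Put
\[
 \varphi(\zeta)=\sum_{j\ge0}\frac{\zeta^j}{j!\,(j+\alpha)!},\qquad\text{so that}\qquad J_\alpha(2\sqrt\zeta)=\zeta^{\alpha/2}\varphi(-\zeta).
\]
Let $\CC$ consist of the two rays $\arg v=\pm2\pi/3$, oriented upwards. We define
\begin{align}
 K^{\rm crit}_\alpha(x,y;\tau)&=\frac{y^\alpha}{2\pi i}\int_0^\infty du\int_{\CC}dv\;u^\alpha\varphi(-ux)\varphi(-vy)\,
 \frac{e^{\tau v+v^2/2-\tau u-u^2/2}}{u-v},\label{Kcrit}\\
 K^{\rm Bes}_\alpha(x,y)&=y^\alpha\int_0^1u^\alpha\varphi(-ux)\varphi(-uy)\,du .\label{KBes}
\end{align}
The second is the Bessel kernel. The first is the hard edge Pearcey kernel in the form of Desrosiers and Forrester \cite{DF}. Its equivalence with the kernel of \cite[Theorem 1.2]{KMW2} was suggested in \cite[Remark 1.5]{KMW2} and proved in \cite{DV}. We say that random points \emph{have limiting kernel} $K$ if they converge in distribution, in the vague topology, to the determinantal process with kernel $K$. At the hard edge the underlying space is $[0,\infty)$.

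Our main result is the following.

\begin{theorem}\label{thm:hard}
For every convex model there are bounded deterministic sequences $\sigma_n$ and $\gamma_n$, with $\inf\gamma_n>0$, such that the following holds with $\tau_n=\sigma_n\sqrt{n/\gamma_n}$.
\begin{enumerate}
\item[\rm(a)] If $\tau_n\to\tau\in\R$, the points $n^{3/2}\gamma_n^{-1/2}s_j^2$ have limiting kernel $K_\alpha^{\rm crit}(x,y;\tau)$.
\item[\rm(b)] If $\tau_n\to-\infty$, there are deterministic $\kappa_n\asymp|\sigma_n|^{1/2}$ such that the points $(n\kappa_ns_j)^2$ have limiting kernel $K^{\rm Bes}_\alpha$.
\item[\rm(c)] If $\tau_n\to+\infty$, then $n^{3/4}s_1\to\infty$ in probability.
\end{enumerate}
For fixed $n$ and fixed data, $\sigma_n$ and $\gamma_n$ are continuous functions of $(V,B,z)$.

If the mean empirical measure of the $s_j$ converges, then its limit has a continuous density $\rho$ on $[0,\infty)$, and $(\sigma_n,\gamma_n)$ has a limit $(\sigma,\gamma)$. If $\sigma>0$ then $\rho$ vanishes near $0$. If $\sigma<0$ then $\rho(0)=\frac2\pi\lim\kappa_n>0$. If $\sigma=0$ then
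\begin{equation}\label{cuberoot}
 \rho(s)\sim\frac{\sqrt3}{\pi}\Big(\frac s\gamma\Big)^{1/3}\qquad\text{as }s\to0 .
\end{equation}
\end{theorem}

All our statements also hold along subsequences, so the three cases are exhaustive. The next result shows that the critical kernel cannot be avoided.

\begin{corollary}\label{cor:cross}
\begin{enumerate}
\item[\rm(a)] If $n^{3/4}s_1$ and its reciprocal are tight in a convex model, then $\tau_n$ is bounded. Thus all limits of the points $n^{3/2}\gamma_n^{-1/2}s_j^2$ are given by \eqref{Kcrit}.
\item[\rm(b)] Let $(V_\theta,B_\theta,z_\theta)$, $0\le\theta\le1$, be a continuous family of convex models with common data, confined uniformly in $\theta$. Suppose that the limiting density is positive at $0$ for $\theta=0$ and vanishes near $0$ for $\theta=1$. Then for every $\tau\in\R$ there are $\theta_n$ along which the limiting kernel is $K_\alpha^{\rm crit}(x,y;\tau)$.
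\item[\rm(c)] For every convex model and every $\tau\in\R$ there is a bounded sequence of shifts $z_n$ for which the limiting kernel is $K_\alpha^{\rm crit}(x,y;\tau)$.
\end{enumerate}
\end{corollary}

We turn to the eigenvalues $\lambda_j$ of $X_1$. The Pearcey kernel is
\[
 K^{\rm Pe}(x,y;\tau)=\frac1{(2\pi i)^2}\int_\Xi dv\int_{-i\infty}^{i\infty}du\;
 \frac{e^{-u^4/4+\tau u^2/2-yu+v^4/4-\tau v^2/2+xv}}{u-v},
\]
where $\Xi$ consists of rays from $\pm\infty e^{i\pi/4}$ to $0$ and from $0$ to $\pm\infty e^{-i\pi/4}$.

\begin{theorem}\label{thm:herm}
Consider a convex model in which the mean spectral measure of $X_1$ converges, as it always does along a subsequence. The limit has a continuous density $\rho$. The set $\{\rho>0\}$ is a finite union of intervals, on which $\rho$ is real analytic. Each point $E$ of the support is of one of the following types.
\begin{enumerate}
\item[\rm(a)] $\rho(E)>0$. Then the points $n\rho(E)(\lambda_j-E)$ have the sine kernel as limiting kernel.
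\item[\rm(b)] $\rho$ vanishes on one side of $E$, and $\rho(x)\sim\pi^{-1}c_E^{3/2}|x-E|^{1/2}$ on the other, with $c_E>0$. Then for some deterministic $E_n\to E$ the points $\pm c_En^{2/3}(\lambda_j-E_n)$ have the Airy kernel as limiting kernel. The sign is $+$ at a right edge.
\item[\rm(c)] $\rho(x)\sim\frac{\sqrt3}{2\pi}(|x-E|/\gamma)^{1/3}$ on both sides of $E$, with $\gamma>0$. Then there are deterministic $E_n\to E$ and $\sigma_n\to0$, given in \eqref{cusppar}, such that the points $n^{3/4}\gamma^{-1/4}(\lambda_j-E_n)$ have limiting kernel $K^{\rm Pe}(x,y;\tau)$ whenever $\sigma_n\sqrt{n/\gamma}\to\tau\in\R$.
\end{enumerate}
\end{theorem}

\begin{remark}
In both theorems the distance $\sigma_n$ to criticality is measured at finite $n$. We do not estimate its rate of convergence. In particular, for a fixed potential with a cube root singularity we do not prove that $\sqrt n\,\sigma_n\to0$.

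The classification of the densities fails without convexity, by \cite{BI,CK}. It also fails for arbitrary sources, since a higher order zero in the density of the source can survive the addition of a Gaussian matrix \cite{CKLW}.
\end{remark}

\subsection{Reduction to non-intersecting paths}

We prove these results by showing that the spectrum is that of non-intersecting Brownian or squared Bessel paths, with random starting points that stay away from the critical saddle points. Throughout, $G\in\HH_n^d$ has density proportional to $e^{-n|G|^2/2}$. Its components are independent GUE matrices.

\begin{theorem}\label{thm:gauss}
Consider a confined model, not necessarily convex. There are $t>0$ and $R_1<\infty$, depending only on the data, and random $A\in\HH_n^d$ independent of $G$, with $\|A\|\le R_1$, such that the total variation distance between the laws of
\[
 X\qquad\text{and}\qquad A+\sqrt t\,G
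\]
tends to $0$ as $n\to\infty$.
\end{theorem}

The reverse heat flow was used for Wigner matrices in \cite{EPRSY}, one entry at a time and with $t\to0$. We apply it to the logarithm of the joint density. The resulting Hamilton-Jacobi equation for trace polynomials was studied forward in time by Jekel \cite{Jek}. It is essential for us that $t$ does not depend on $n$.

The group $U(N)$ acts on $\HH_{kN}$ and $\HH_{2kN}$ by conjugation with $I\otimes O$, $O\in U(N)$. We call a random Hermitian matrix $D$ of size $n'\in\{n,2n\}$ \emph{admissible} with constant $L$ if it has the law of $T(G)$, where $T:\HH_n^d\to\HH_{n'}$ is $L$-Lipschitz for the norm $|\cdot|$ and is equivariant, that is, commutes with this action. In a convex model $A_1$ will be admissible.

\begin{theorem}\label{thm:gap}
For all $\Lambda,L,d,k$ there are $r,C>0$ with the following property. Let $D$ be admissible with constant $L$, and let $\nu$ be its mean spectral measure. If $u\in\R$ and
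\begin{equation}\label{gaphyp}
 \int\frac{d\nu(a)}{(a-u)^2+r^2}\le\Lambda,
\end{equation}
then, for $n\ge2$, the probability that $D$ has an eigenvalue in $[u-r,u+r]$ is at most $C(\log n)^{10}/n$.
\end{theorem}

This one statement excludes both outlying eigenvalues and densities that vanish faster than linearly. The inequality behind it is modelled on the ultracontractivity of the free Ornstein-Uhlenbeck semigroup \cite{Boz}, in the form of a super-Poincar\'e inequality \cite{Wang}. We combine it with De Giorgi's iteration.

Below, $C$ denotes constants that do not depend on $n$, and $\O_P$ denotes a bound in probability. We write $\langle M\rangle$ for the normalized trace of a square matrix $M$.

\section{First transformation: the backward heat flow}

We put $R_1=R_0+\min(1,(R-R_0)/2)$, and fix $S\ge4\max(1,R_1,\|B\|)$ depending only on the data.

\subsection{Trace polynomials}

\begin{definition}
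To each non-empty word $w$ in the letters $x_1,\dots,x_d,b_1,\dots,b_m$ we associate a symbol $[w]$, and we put $[\emptyset]=1$. A \emph{trace polynomial} is a polynomial in these commuting symbols. It defines a function on $\HH_n^d$ through $[w]\mapsto\langle w(X,B)\rangle$. The monomial $P=\prod_i[w_i]$ has degree $p=\sum_i|w_i|$ and weight
\[
 W(P)=(1+p)^3\prod_ig(|w_i|),\qquad g(\ell)=\frac{S^\ell}{(1+\ell)^2}.
\]
For $U=\sum c_PP$ we put $\|U\|_*=\sum|c_P|W(P)$.
\end{definition}

We use the operators $\LL U=n^{-1}\Delta U$ and $\Gamma(U,U')=n\nabla U\cdot\nabla U'$. An orthonormal basis $(e_a)$ of $\HH_n$ satisfies $\sum_ae_aMe_a=(\tr M)I$ and $\sum_a\tr(Me_a)\tr(M'e_a)=\tr MM'$. Hence
\begin{equation}\label{LGamma}
 \LL[w]=2\sum_j\ \sum_{w=w_1x_jw_2x_jw_3}[w_2][w_3w_1],\qquad
 \Gamma([w],[w'])=\sum_j\sum_{\substack{w=w_1x_jw_2\\ w'=w_1'x_jw_2'}}[w_2w_1w_2'w_1'] .
\end{equation}
Moreover $\Gamma$ is a derivation in each argument, and
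\begin{equation}\label{product}
 \LL(UU')=U'\LL U+U\LL U'+2n^{-2}\Gamma(U,U').
\end{equation}
These rules define $\LL$ and $\Gamma$ on trace polynomials. The weights are chosen so that both operators cost only one power of the degree.

\begin{lemma}\label{lem:norms}
Let $U,U'$ be trace polynomials of degree at most $p$.
\begin{enumerate}
\item[\rm(a)] With an absolute constant $C$,
\[
 \|\LL U\|_*\le C(p+p^4n^{-2})\|U\|_*,\qquad \|\Gamma(U,U')\|_*\le Cp\,\|U\|_*\|U'\|_* .
\]
\item[\rm(b)] If $U$ is real on $\HH_n^d$ and $\|X\|\le R_1$, then
\[
 |U(X)|\le\|U\|_*,\qquad \|n\nabla U(X)\|\le\|U\|_*,\qquad n\,|\nabla^2U(X)(Y,Y)|\le\|U\|_*|Y|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell,\ell'\ge1$ we have
\begin{equation}\label{gbounds}
 \sum_{i=0}^{\ell-2}g(i)g(\ell-2-i)\le Cg(\ell),\qquad g(\ell+\ell'-2)\le16\min(\ell,\ell')^2g(\ell)g(\ell').
\end{equation}
If $|w|=\ell$, the first sum in \eqref{LGamma} has at most $\ell$ terms for each value of $|w_2|$. So splitting $[w]$ multiplies the product of the $g$'s by at most $C\ell$ in total. The second sum has at most $\ell\ell'$ terms, so joining two traces multiplies it by at most $C\ell\ell'\min(\ell,\ell')^2$. We sum over the traces and the pairs of traces in a monomial, using \eqref{product}. Since $\LL$ does not raise the degree, this gives the first bound in (a). For monomials $P,P'$ of degrees $p_1\le p_2$ we get
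\[
 \frac{\|\Gamma(P,P')\|_*}{W(P)W(P')}\le C\,\frac{(1+p_1+p_2)^3\,p_1^3p_2}{(1+p_1)^3(1+p_2)^3}\le Cp_2,
\]
which is the second bound.

For (b) note that $g(\ell)\ge(S/4)^\ell$, and that each letter has norm at most $S/4$. For a monomial of degree $p$, each component of $n\nabla P$ is a sum of at most $p$ matrices of norm at most $(S/4)^p$. The second derivative is a sum of at most $p^2$ terms. By the Cauchy-Schwarz inequality each of them is at most $(S/4)^p|Y|^2/n$, whether the two copies of $Y$ lie in the same trace or not.
\end{proof}

\subsection{The backward potential}

The function $e^{-n^2U}$ is annihilated by $\partial_s+\frac1{2n}\Delta$ if and only if $2\partial_sU=-\LL U+\Gamma(U,U)$. We solve this equation to high order in $s$.

\begin{definition}
Let $U_0$ be the trace polynomial $\langle V\rangle$, and define
\begin{equation}\label{recursion}
 2(j+1)U_{j+1}=-\LL U_j+\sum_{i=0}^j\Gamma(U_i,U_{j-i}).
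\end{equation}
With $J=\lfloor\sqrt n\rfloor$ we put
\[
 U^s=\sum_{j=0}^Js^jU_j,\qquad \mathcal E^s=\partial_sU^s+\tfrac12\LL U^s-\tfrac12\Gamma(U^s,U^s).
\]
\end{definition}

All these functions are real on $\HH_n^d$, since $U_0$ is.

\begin{lemma}\label{lem:backward}
There are $s_0,C>0$, depending only on the data, such that for $0\le s\le s_0$
\[
 \|U^s-U_0\|_*\le Cs,\qquad \|\mathcal E^s\|_*\le CJ^32^{-J}.
\]
\end{lemma}

\begin{proof}
By induction $\deg U_j\le(j+1)\deg V$. For $j\le J$ the cube of this degree is $\O(n^2)$. So Lemma~\ref{lem:norms}(a) produces a factor $C(j+1)$, which cancels against the left-hand side of \eqref{recursion}:
\[
 \|U_{j+1}\|_*\le C\Big(\|U_j\|_*+\sum_{i=0}^j\|U_i\|_*\|U_{j-i}\|_*\Big),\qquad j\le J .
\]
Let $C_0\ge\|U_0\|_*$. Then $\|U_j\|_*$ is bounded by the $j$th Taylor coefficient of the solution $y(s)$ of $y=C_0+Cs(y+y^2)$ that is analytic at $s=0$. Thus $\|U_j\|_*\le C_1^{j+1}$ for $j\le J$. We take $s_0=1/(2C_1)$, and the first bound follows. By \eqref{recursion},
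\[
 2\mathcal E^s=s^J\LL U_J-\sum_{i,j\le J,\ i+j\ge J}s^{i+j}\,\Gamma(U_i,U_j).
\]
There are $\O(J^2)$ terms, each of norm at most $CJ2^{-J}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gauss}}

Put $\delta=(R_1-R_0)/3$. By Lemmas~\ref{lem:norms} and \ref{lem:backward} we have $\|n\nabla U^s(X)\|\le C_2$ for $\|X\|\le R_1$ and $s\le s_0$. We take any $0<t\le\min(s_0,1/2)$ with $3\sqrt t+C_2t\le\delta$, and let $A$ have the law
\begin{equation}\label{lawA}
 \frac1{\mathcal Z_n'}\,e^{-n^2U^t(A)}\,\mathbf 1_{\|A\|\le R_0+\delta}\,dA .
\end{equation}

Let $\mathbb W$ be the $\sigma$-finite law of Brownian motion $(Y_s)_{0\le s\le t}$ in $\HH_n^d$, with generator $\frac1{2n}\Delta$ and with Lebesgue measure as initial distribution. It is invariant under time reversal. We compare two probability measures on paths.

The measure $\QQ$ has density \eqref{lawA}, evaluated at $Y_t$, with respect to $\mathbb W$. By time reversal, $Y_0$ has under $\QQ$ the law of $A+\sqrt t\,G$.

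Under the measure $\PP$, the point $Y_0$ has the law \eqref{model}, and $Y$ is a Brownian motion with the bounded drift $-n\nabla U^s(Y_s)\mathbf 1_{\|Y_s\|<R_1}$. Consider the event
\[
 \mathcal G=\Big\{\sup_{s\le t}\|Y_s\|<R_1,\ \|Y_t\|\le R_0+\delta\Big\}.
\]
On $\mathcal G$, Girsanov's theorem and then It\^o's formula give
\begin{align*}
 \frac{d\PP}{d\mathbb W}
 &=\frac1{\mathcal Z_n}\exp\Big(-n^2U_0(Y_0)-n^2\int_0^t\nabla U^s(Y_s)\cdot dY_s-\frac{n^2}2\int_0^t\Gamma(U^s,U^s)(Y_s)\,ds\Big)\\
 &=\frac1{\mathcal Z_n}\exp\Big(-n^2U^t(Y_t)+n^2\int_0^t\mathcal E^s(Y_s)\,ds\Big).
\end{align*}
By Lemma~\ref{lem:backward} it follows that
\begin{equation}\label{ratio}
 \frac{d\PP}{d\QQ}=\frac{\mathcal Z_n'}{\mathcal Z_n}\,(1+o(1))\qquad\text{uniformly on }\mathcal G .
\end{equation}

Since $\PP(\|G\|>3)\to0$, L\'evy's maximal inequality shows that a Brownian motion started at $0$ has norm at most $3\sqrt t$ throughout $[0,t]$, with probability tending to one. Applied backwards from time $t$, this gives $\QQ(\mathcal G)\to1$. Applied forwards, together with confinement and the bound on the drift, it gives $\PP(\mathcal G)\to1$. Integrating \eqref{ratio} over $\mathcal G$ we find $\mathcal Z_n'/\mathcal Z_n\to1$. Hence the total variation distance between $\PP$ and $\QQ$ tends to $0$, and so does the distance between the two laws of $Y_0$. \qed

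\section{Second transformation: a contraction}

From now on the model is convex. We use Caffarelli's contraction theorem \cite{Caf} in the following form. Let $e^{-\Phi}$ be a probability density on $\HH_n^d$, with $\Phi$ allowed to be $+\infty$, and suppose that $\Phi-n|\cdot|^2/(2L^2)$ is convex. Then the unique gradient of a convex function that maps the law of $G$ to this density is $L$-Lipschitz. If $\Phi$ is invariant under $U(N)$, then by uniqueness the map is equivariant.

\begin{lemma}\label{lem:admissible}
If $t$ is small enough, depending only on the data, then $A_1$ and, for $d\ge2$ and every $z\in\C$,
\begin{equation}\label{defD}
 D_z=\begin{pmatrix}0&A_z\\A_z^*&0\end{pmatrix},\qquad A_z=\frac{A_1+iA_2}{\sqrt2}-zI,
\end{equation}
are admissible with constant $L=\sqrt{2/c}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:norms}(b) and \ref{lem:backward}, the Hessians of $n^2U^t$ and $n\tr V$ differ by at most $Ctn$ on the convex set $\|A\|\le R_0+\delta$. For small $t$ the Hessian of $n^2U^t$ is therefore at least $cn/2$. The density \eqref{lawA} is invariant, because the $B_i$ commute with $I\otimes O$. So $A$ is an equivariant $L$-Lipschitz image of a Gaussian tuple. The maps $A\mapsto A_1$ and $A\mapsto D_z$ are equivariant and $1$-Lipschitz.
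\end{proof}

We fix such a $t$. If $\mu$ is the empirical spectral measure of an admissible matrix and $f$ is a Lipschitz function, then the Gaussian Poincar\'e inequality gives
\begin{equation}\label{poincare}
 \Var\mu(f)\le C\,\mathrm{Lip}(f)^2\,n^{-2}.
\end{equation}

We also justify the comment after Definition~\ref{def:model}. The argument is standard, compare \cite{GMS}.

\begin{lemma}\label{lem:confined}
Assume conditions 1 and 2 of Definition~\ref{def:model}. Then $\PP(\|X\|\le R_0)\to1$ for some $R_0$ that depends only on $c,d,k$ and on a bound for the norm of $\nabla\tr V$ at $X=0$.
\end{lemma}

\begin{proof}
Let $\Phi=n\tr V$. The divergence theorem gives $\E\,X\cdot\nabla\Phi(X)\le dn^2$, since the field $X$ points out of the ball. By convexity $X\cdot\nabla\Phi(X)\ge cn|X|^2-Cn^{3/2}|X|$. Hence $\E|X|^2\le Cn$. By invariance $\E X_j\in\HH_k\otimes I_N$, so that $\|\E X\|^2\le Ck$. For a unit vector $\xi$, Caffarelli's theorem and Gaussian concentration give $\PP(|\xi^*(X_j-\E X_j)\xi|>s)\le2e^{-cns^2/2}$. A union bound over a $1/4$-net of at most $9^{2n}$ unit vectors completes the proof.
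\end{proof}

\section{The gap in the starting points}

In this section we prove Theorem~\ref{thm:gap}. For a random matrix $F$ we write $\|F\|_p=(\E\langle(F^*F)^{p/2}\rangle)^{1/p}$. These norms satisfy H\"older's inequality.

\subsection{Equivariant polynomials}

\begin{lemma}\label{lem:hyper}
For each $j$ there are $C_j$ and $N_j$ such that, for $N\ge N_j$, every equivariant polynomial map $F:\HH_n^d\to\HH_{n'}$ of degree at most $j$ satisfies
\[
 \|F(G)\|_4\le C_j\|F(G)\|_2 .
\]
\end{lemma}

\begin{proof}
Expanding in an orthonormal basis of $\HH_k$, we identify $G$ with $dk^2$ independent GUE matrices of size $N$, whose entries have variance $1/(kN)$. Each $N\times N$ block of $F$ is an equivariant polynomial function of these matrices. The number of blocks is bounded, so it is enough to treat one of them, again called $F$.

The map $F$ extends to a $GL_N(\C)$-equivariant polynomial map of complex matrices. By Procesi's theorem \cite{Pro}, such a map is a linear combination of words multiplied by products of traces of words. Thus
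\[
 F=\sum_{|w|\le j}c_w\,w ,
\]
where $w$ runs over words in the $dk^2$ matrices and the $c_w$ are scalar polynomials of degree at most $j$. By Gaussian hypercontractivity the $L^2$, $L^4$ and $L^8$ norms of $c_w$ are comparable, with constants that depend only on $j$. Since $\|w\|_8\le C$, we obtain
\[
 \|F\|_4^2\le C\sum_w\E|c_w|^2 .
\]

By Voiculescu's theorem \cite{Voi}, the Gram matrix $(\langle w^*w'\rangle)_{|w|,|w'|\le j}$ converges in probability to the Gram matrix of the same words in free semicircular variables. The limit is positive definite, because in the full Fock space different words applied to the vacuum have different leading terms. So there are $c_0>0$ and an event $\Omega$, not depending on $F$, with $\PP(\Omega)\to1$ and $\langle F^*F\rangle\ge c_0\sum|c_w|^2$ on $\Omega$. By hypercontractivity again, $\E|c_w|^2\mathbf 1_{\Omega^c}\le C\,\PP(\Omega^c)^{1/2}\,\E|c_w|^2$. For large $N$ we conclude that $\|F\|_2^2\ge\frac12c_0\sum_w\E|c_w|^2$.
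\end{proof}

\subsection{A Sobolev inequality}

Let $D=T(G)$ be admissible, with eigenvalues $a_i$ and empirical spectral measure $\mu$, and let $\nu=\E\mu$. We write $f[x,y]=(f(x)-f(y))/(x-y)$ and $f[x,x]=f'(x)$.

\begin{lemma}\label{lem:sobolev}
For each $\delta>0$ there is $C_\delta$, depending also on $L,d,k$, such that for $N\ge C_\delta$ and all real $f\in C^1_c(\R)$,
\begin{equation}\label{sobolev}
 \nu(f^2)\le\delta\,\E\iint f[x,y]^2\,d\mu(x)\,d\mu(y)+C_\delta\,\nu(|f|)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $F=f(T(G))$, so that $\|F\|_p^p=\nu(|f|^p)$, and let $F=\sum_{i\ge0}F_i$ be its expansion in Hermite polynomials of degree $i$ in $G$. The action of $U(N)$ is orthogonal, so each $F_i$ is equivariant.

In an eigenbasis of $D$, the derivative of $D\mapsto f(D)$ multiplies the $(p,q)$ entry by $f[a_p,a_q]$. Its squared Hilbert-Schmidt norm is thus $\sum_{p,q}f[a_p,a_q]^2$. The derivative of $T$ has operator norm at most $L$ almost everywhere. Since the coordinates of $G$ have variance $1/n$, we get
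\[
 \sum_ii\,\|F_i\|_2^2=\frac1{nn'}\,\E\sum_a|\partial_aF|^2\le2L^2\mathcal D,
 \qquad \mathcal D=\E\iint f[x,y]^2\,d\mu\,d\mu ,
\]
where $\partial_a$ are the derivatives along an orthonormal basis of $\HH_n^d$.

Let $F'=\sum_{i\le j}F_i$. By Lemma~\ref{lem:hyper},
\[
 \|F'\|_2^2=\E\langle FF'\rangle\le\|F\|_{4/3}\|F'\|_4\le C_j\|F\|_{4/3}\|F'\|_2 .
\]
Also $\|F\|_{4/3}^2\le\|F\|_1\|F\|_2$. Therefore
\[
 \|F\|_2^2\le C_j^2\|F\|_1\|F\|_2+\frac{2L^2}j\mathcal D\le\frac12\|F\|_2^2+\frac12C_j^4\|F\|_1^2+\frac{2L^2}j\mathcal D .
\]
We obtain \eqref{sobolev} by taking $j\ge4L^2/\delta$.
\end{proof}

We apply this to cutoff functions. Put
\[
 M(s)=\nu([-s,s]),\qquad \psi_{s,h}(y)=\big((|y|-s)_++h\big)^{-2}.
\]

\begin{lemma}\label{lem:step}
For each $\Lambda'$ there is $C_*\ge1$ such that the following holds for $N\ge C_*$. If $0<h\le1$, $s>3h$ and $\nu(\psi_{s,h})\le\Lambda'$, then
\[
 M(s-3h)\le C_*\big(h^{-2}M(s)^2+h^{-8}n^{-2}\big).
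\]
\end{lemma}

\begin{proof}
Take $C^1$ functions $f$ and $\chi$ with values in $[0,1]$ and derivatives bounded by $2/h$. We require that $f=1$ for $|x|\le s-3h$ and $f=0$ for $|x|\ge s-2h$, and that $\chi=1$ for $|x|\le s-h$ and $\chi=0$ for $|x|\ge s$. With $\psi=\psi_{s,h}$ we have
\[
 f[x,y]^2\le f(x)^2\psi(y)+f(y)^2\psi(x)+4h^{-2}\chi(x)\chi(y).
\]
Indeed, the last term suffices if $|x|,|y|\le s-h$. If $|y|>s-h$, then $f(y)=0$ and $|x-y|^{-2}\le\psi(y)$ for $x$ in the support of $f$. The case $|x|>s-h$ is symmetric.

By \eqref{poincare} we have $\E\mu(\chi)^2\le M(s)^2+Ch^{-2}n^{-2}$ and $\PP(\mu(\psi)>\Lambda'+1)\le Ch^{-6}n^{-2}$. Since $\psi\le h^{-2}$, it follows that
\[
 \E\iint f[x,y]^2\,d\mu\,d\mu\le2(\Lambda'+1)\,\nu(f^2)+4h^{-2}M(s)^2+Ch^{-8}n^{-2}.
\]
We insert this in \eqref{sobolev} with $\delta=1/(4\Lambda'+4)$ and move the term $\nu(f^2)$ to the left. The lemma follows from $M(s-3h)\le\nu(f^2)$ and $\nu(|f|)\le M(s)$.
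\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

We may assume that $u=0$ and, after increasing $C$, that $N$ is large. Let $C_*$ be the constant of Lemma~\ref{lem:step} for $\Lambda'=180\Lambda+1$, and put $\varepsilon=1/(16C_*)$. We take $r=2^{-p}$ with an integer $p\ge252\Lambda/\varepsilon$.

We first find a scale where the mass is small. For every real $a$,
\[
 \sum_{i=0}^p4^i\,\mathbf 1_{|a|\le2^{1-i}}\le\frac43\min(4^p,4a^{-2})\le\frac7{a^2+r^2}.
\]
By \eqref{gaphyp} there is therefore $\ell=2^{-i}\in[r,1]$ with $36M(2\ell)/\ell^2\le\varepsilon$. Put
\[
 r_j=\ell(1+2^{-j}),\qquad h_j=\frac{\ell\,2^{-j}}6,\qquad y_j=\frac{M(r_j)}{h_j^2}.
\]
Then $r_{j+1}=r_j-3h_j$ and $y_0\le\varepsilon$.

The function $\psi_{r_j,h_j}(y)$ is at most $144/y^2\le180/(y^2+r^2)$ for $|y|>2\ell$. It is at most $4h_i^{-2}$ for $r_{i+1}<|y|\le r_i$ with $i<j$, and it equals $h_j^{-2}$ for $|y|\le r_j$. Hence
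\[
 \nu(\psi_{r_j,h_j})\le180\Lambda+4\sum_{i\le j}y_i .
\]
So Lemma~\ref{lem:step} gives
\begin{equation}\label{iterate}
 y_{j+1}\le4C_*\big(y_j^2+h_j^{-10}n^{-2}\big)\qquad\text{provided that }\sum_{i\le j}y_i\le\frac14 .
\end{equation}

Let $j_0\le\infty$ be the first index with $y_j<h_j^{-5}n^{-1}$. By induction, for $j<j_0$ we have $y_{j+1}\le8C_*y_j^2\le y_j/2$. In particular the sums in \eqref{iterate} are at most $2\varepsilon$ for all $j\le j_0$, and $8C_*y_j\le2^{-2^j}$. Since $y_j\ge1/n$ for $j<j_0$, we must have $2^{j_0}\le2\log_2n$. One more application of \eqref{iterate} gives
\[
 M(r)\le y_{j_0+1}\le8C_*h_{j_0}^{-10}n^{-2}\le C(\log n)^{10}n^{-2}.
\]
The expected number of eigenvalues in $[-r,r]$ is $n'M(r)$, and the theorem follows. \qed

\section{The limiting density}

\subsection{Classification of the singular points}

For a compactly supported probability measure $\nu$ we put
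\begin{equation}\label{defH}
 H(w)=w-t\int\frac{d\nu(a)}{a-w},\qquad I(u)=t\int\frac{d\nu(a)}{(a-u)^2}\in(0,\infty].
\end{equation}
Off the support we have $H'=1-I$. Let $\nu^t$ be the free convolution of $\nu$ with the semicircle law of variance $t$. Biane \cite{Bia} proved the following. The function
\[
 v(u)=\inf\Big\{v\ge0:\ t\int\frac{d\nu(a)}{(a-u)^2+v^2}\le1\Big\}
\]
is continuous, and it is positive exactly where $I(u)>1$. The map $u\mapsto x(u)=H(u+iv(u))$ is an increasing homeomorphism of $\R$. The measure $\nu^t$ has density $v(u)/(\pi t)$ at $x(u)$, and this density is analytic where it is positive.

\begin{lemma}\label{lem:shape}
Let $D_n$ be admissible matrices with a common constant and with uniformly bounded norms, whose mean spectral measures converge to $\nu$.
\begin{enumerate}
\item[\rm(a)] The set $\{I\le2\}$ has positive distance to $\supp\nu$. The largest distance from an eigenvalue of $D_n$ to $\supp\nu$ tends to $0$ in probability.
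\item[\rm(b)] The density of $\nu^t$ is positive on a finite union of intervals. Each endpoint is of the form $E=H(u)$, with $u\notin\supp\nu$ and $H'(u)=0$. If $H''(u)\ne0$, the density behaves as in Theorem~\ref{thm:herm}(b), with $c_E^3=2/(t^2|H''(u)|)$. Otherwise it behaves as in Theorem~\ref{thm:herm}(c), with
\begin{equation}\label{defgamma}
 \gamma=-\frac{t^3}6H'''(u)=t^4\int\frac{d\nu(a)}{(a-u)^4}>0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $I(u)\le t\Lambda$, and let $r$ be given by Theorem~\ref{thm:gap} for $\Lambda+1$. By weak convergence the hypothesis of that theorem holds for large $n$. So with probability tending to one there is no eigenvalue in $[u-r,u+r]$, and $\nu$ has no mass in the interior of this interval. With $\Lambda=2/t$ we get the first assertion of (a). For the second we take $\Lambda=\varepsilon^{-2}$. A bounded set of points at distance at least $\varepsilon$ from $\supp\nu$ is then covered by finitely many such intervals.

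By (a), the set $\{I\le1\}$ meets only finitely many components of $\R\setminus\supp\nu$. On each of them $I$ is analytic, $I''>0$, and $I>2$ near the finite endpoints. Thus $\{I\le1\}$ is a finite union of closed intervals and isolated points. At an endpoint $u$ of an interval we have $I(u)=1$ and $I'(u)\ne0$. At an isolated point we have $I(u)=1$ and $I'(u)=0$. Accordingly,
\[
 H(u+w)-E\sim\tfrac12H''(u)w^2\qquad\text{or}\qquad H(u+w)-E\sim-\gamma t^{-3}w^3 .
\]
The density is positive on one side of $E$ in the first case and on both sides in the second. Where it is positive it equals $\operatorname{Im}w/(\pi t)$, with $w$ the small solution of $H(u+w)=x$ in the upper half-plane. This gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:herm}}

We use the following known results on the GUE with a deterministic source.

\begin{proposition}\label{prop:known}
Let $\nu$ have compact support, with $\{I\le1\}\cap\supp\nu=\emptyset$. Let $D_n\in\HH_n$ be deterministic, with spectral measures that converge to $\nu$ and with eigenvalues that approach $\supp\nu$ uniformly. Define $H_n$ by \eqref{defH} from the spectral measure of $D_n$. Then the eigenvalues of $D_n+\sqrt t\,G_1$ have the local limits listed in Theorem~\ref{thm:herm}, where $\rho$ is the density of $\nu^t$ and the parameters are as follows. At an edge $E=H(u)$ we take $E_n=H_n(u_n)$, where $u_n\to u$ is a zero of $H_n'$. At a cusp $E=H(u)$ we take
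\begin{equation}\label{cusppar}
 E_n=H_n(u_n),\qquad\sigma_n=tH_n'(u_n),\qquad\text{where }H_n''(u_n)=0,\quad u_n\to u .
\end{equation}
\end{proposition}

The bulk statement is in \cite{Shc} and the edge statement is in \cite{CP}. The cusp statement is the Gaussian case of the main theorem of \cite{EKS}, restated in \cite[Section 2]{CEKS}, and we explain the change of notation. That theorem requires the eigenvalues of $D_n$ to stay away from $\zeta+tm_n(\zeta)$ for $\operatorname{Re}\zeta$ near $E$, where $m_n$ is the Stieltjes transform of the finite $n$ free convolution. This holds because $u\notin\supp\nu$. Its Pearcey parameter is $3(\Delta/4)^{2/3}\gamma^{-1/6}\sqrt n$ if the free convolution has a small gap of length $\Delta$, and $-\pi^2\rho_{\min}^2\sqrt{\gamma n}$ if its density has a small minimum $\rho_{\min}$. The kernel is centered at the middle of the gap or at the minimum. Now
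\[
 H_n(u_n+tw)=E_n+\sigma_nw-(\gamma+o(1))w^3+\O(w^4).
\]
Hence $\Delta\sim4(\sigma_n/3)^{3/2}\gamma^{-1/2}$ for $\sigma_n>0$, and $\pi^2\rho_{\min}^2\sim-\sigma_n/\gamma$ for $\sigma_n<0$. In the double scaling limit the parameter therefore tends to $\tau$, and the center is $E_n+o(n^{-3/4})$.

\begin{proof}[Proof of Theorem~\ref{thm:herm}]
By Theorem~\ref{thm:gauss} we may replace $X_1$ by $A_1+\sqrt t\,G_1$. Let $\nu_n$ be the mean spectral measure of $A_1$. If $\nu_n\to\nu$ along a subsequence, then the empirical measure of $A_1$ tends to $\nu$ in probability by \eqref{poincare}, and that of $A_1+\sqrt t\,G_1$ tends to $\nu^t$ by Pastur's theorem \cite{Pas}. Since free cumulants add, $\nu^t$ determines $\nu$. So the whole sequence $\nu_n$ converges, and Lemmas~\ref{lem:admissible} and \ref{lem:shape} give the statements about $\rho$.

Let $E=H(u)$ be an edge or a cusp. By Lemma~\ref{lem:shape}(a) there is $r>0$ such that, with probability tending to one, $A_1$ has no eigenvalue within distance $3r$ of $u$. Take a smooth $\chi$ with $\chi(a)=0$ for $|a-u|\le2r$ and $\chi(a)=1$ for $|a-u|\ge3r$. We define the deterministic numbers $E_n$ and $\sigma_n$ as in Proposition~\ref{prop:known}, from the function
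\[
 H_n(w)=w-t\int\frac{\chi(a)\,d\nu_n(a)}{a-w}.
\]
Let $\widehat H_n$ be the random function \eqref{defH} built from the empirical measure of $A_1$. We integrate \eqref{poincare} over the circle $|w-u|=r$ and use Cauchy's formula. This shows that $\widehat H_n-H_n$ and its first three derivatives are $\O_P(1/n)$ for $|w-u|\le r/2$. The zero $u$ of $H'$, respectively $H''$, is simple. So the parameters defined by $\widehat H_n$ differ from $E_n$ and $\sigma_n$ by $\O_P(1/n)$, which is negligible on the scales $n^{-2/3}$, $n^{-3/4}$ and $n^{-1/2}$.

Every subsequence has a further subsequence along which all these convergences in probability hold almost surely. We apply Proposition~\ref{prop:known} conditionally on $A_1$ and then take expectations.
\end{proof}

\section{The limiting kernel at the hard edge}

\subsection{Expression for the kernel}

By Theorem~\ref{thm:gauss} we may replace $Z$ by $A_z+\sqrt{t/2}\,(G_1+iG_2)$. The second term has independent complex Gaussian entries of variance $t/n$. Let $a_1,\dots,a_{n-\alpha}$ be the singular values of $A_z$ with its last $\alpha$ rows deleted. They are almost surely positive and distinct. The following formula is known, see \cite{DF}. We include the short derivation to fix the normalization.

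\begin{lemma}\label{lem:kernel}
Let $\lambda>0$. Conditionally on $A$, the points $\lambda ns_j^2/t$ are determinantal with kernel
\begin{equation}\label{Kn}
 K_n(x,y)=\frac{y^\alpha}{2\pi i}\int_0^\infty du\int_\CC dv\;u^\alpha\varphi(-ux)\varphi(-vy)\,\frac{\Pi(u)}{\Pi(v)}\,\frac1{u-v},
\end{equation}
where
\[
 \Pi(u)=e^{-\lambda u}\prod_j\Big(1+\frac{\lambda t\,u}{na_j^2}\Big).
\]
\end{lemma}

\begin{proof}
By a change of variables it suffices to take $\lambda=1$. Put $\xi_j=na_j^2/t$. The points are the positions of non-intersecting squared Bessel paths started at the $\xi_j$, see \cite{KO}. Their density is proportional to
\[
 \det[x_j^{i-1}]\,\det[p(\xi_i,x_j)],\qquad p(\xi,x)=x^\alpha e^{-\xi-x}\varphi(\xi x).
\]
For a polynomial $P$ put $\widetilde P(x)=e^x\int_0^\infty P(-u)u^\alpha e^{-u}\varphi(-ux)\,du$. Then $\widetilde P$ is a polynomial of the same degree, and $\int_0^\infty\widetilde P(x)p(\xi,x)\,dx=P(\xi)$. To see this, use $\int_0^\infty u^\alpha e^{-su}\varphi(bu)\,du=s^{-\alpha-1}e^{b/s}$. For $P(\xi)=e^{-\theta\xi}$ it gives $\widetilde P(x)=(1-\theta)^{-\alpha-1}e^{-\theta x/(1-\theta)}$ and then the stated identity. Now expand in powers of $\theta$.

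Let $P_j$ be the Lagrange polynomials for the nodes $\xi_j$. Then $\widetilde P_j$ and $p(\xi_j,\cdot)$ are biorthogonal, so $\sum_j\widetilde P_j(x)p(\xi_j,y)$ is a correlation kernel. In \eqref{Kn} we close $\CC$ to the left, which is allowed because $1/\Pi(v)$ decays exponentially there and
\begin{equation}\label{phibound}
 |\varphi(\zeta)|\le e^{2\sqrt{|\zeta|}} .
\end{equation}
The residues at $v=-\xi_j$ give this sum multiplied by $e^{y-x}$, a factor that does not affect the correlation functions.
\end{proof}

The estimates of $\Pi$ come from the function $\Theta(\zeta)=(1+\zeta)e^{-\zeta}$.

\begin{lemma}\label{lem:theta}
Let $0<q_j\le q_*$ and $Q=\sum q_j^2$. With an absolute constant $c_1>0$,
\begin{align*}
 \prod_j|\Theta(q_j\zeta)|&\le\exp\big(-c_1Q\min(|\zeta|^2,|\zeta|/q_*)\big), &&\zeta\ge-1/q_*,\\
 \prod_j|\Theta(q_j\zeta)|&\ge\exp\big(c_1Q\min(|\zeta|^2,|\zeta|/q_*)\big), &&\zeta\in\CC .
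\end{align*}
\end{lemma}

\begin{proof}
For $\zeta>-1$ we have $\log(1+\zeta)-\zeta\le-c_1\min(\zeta^2,|\zeta|)$. For $\zeta=se^{\pm2\pi i/3}$ we have $2\log|\Theta(\zeta)|=\log(1-s+s^2)+s$. This function vanishes at $0$ and has derivative $(s+s^2)/(1-s+s^2)\ge\min(s,1)$. It remains to note that $\min(q_j^2s^2,q_js)\ge q_j^2\min(s^2,s/q_*)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hard}}

Let $\nu_n$ be the mean spectral measure of the matrix $D_z$ in \eqref{defD}. It is the symmetrized mean distribution of the singular values of $A_z$. Let $r$ be given by Theorem~\ref{thm:gap} for $\Lambda=2/t$. It depends only on the data.

\begin{definition}
With $m_{p}=\int\max(|a|,r)^{-p}\,d\nu_n(a)$ we put
\begin{equation}\label{defsigma}
 \sigma_n=t(1-t\,m_2),\qquad\gamma_n=t^4m_4 .
\end{equation}
\end{definition}

These numbers are bounded, and $\inf\gamma_n>0$ because $\|A_z\|$ is bounded. They are continuous in $(V,B,z)$, since the density \eqref{lawA} is continuous in $(V,B)$.

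We use two facts. First, if $\sigma_n\ge-t$ then $m_2\le2/t$, and \eqref{gaphyp} holds at $u=0$. Deleting rows of a square matrix does not decrease its least singular value. So Theorem~\ref{thm:gap} gives
\begin{equation}\label{gapA}
 \PP\big(\min_ja_j>r\big)\to1\qquad\text{if }\sigma_n\ge-t .
\end{equation}
Second, by \eqref{poincare} and interlacing,
\begin{equation}\label{conc}
 \frac1n\sum_jf(a_j)=\int f(|a|)\,d\nu_n(a)+\O_P(1/n)
\end{equation}
for monotone $f$, which may depend on $n$ as long as $\sup|f|$ and $\mathrm{Lip}(f)$ are bounded.

Locally uniform convergence of kernels on $[0,\infty)^2$ implies convergence in distribution of the determinantal processes. As in the previous section, it is therefore enough to prove such convergence for \eqref{Kn}, along subsequences on which the random parameters converge almost surely.

\medskip\noindent\emph{Cases (a) and (c).} Here $\sigma_n\ge-t$ for large $n$. We take $\lambda=t\sqrt{n/\gamma_n}$, so that the points in Lemma~\ref{lem:kernel} are $n^{3/2}\gamma_n^{-1/2}s_j^2$. With $q_j=\lambda t/(na_j^2)$ we have
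\[
 \Pi(u)=e^{-\widehat\tau u}\prod_j\Theta(q_ju),\qquad\widehat\tau=\lambda-\sum_jq_j .
\]
By \eqref{defsigma}, \eqref{gapA} and \eqref{conc},
\[
 \max_jq_j=\O_P(n^{-1/2}),\qquad\sum_jq_j^2=1+\O_P(n^{-1}),\qquad\widehat\tau=\tau_n+\O_P(n^{-1/2}).
\]
In case (a) it follows that $\Pi(u)\to e^{-\tau u-u^2/2}$ for every $u\in\C$. In case (c) we have $\Pi(u)/\Pi(v)\to0$ for $u>0$ and $v\in\CC$.

In both cases $\widehat\tau$ is bounded below, so Lemma~\ref{lem:theta} gives $|\Pi(u)/\Pi(v)|\le Ce^{-u-|v|}$ for large $n$. We also have \eqref{phibound} and $|u-v|\ge(u+|v|)/2$. By dominated convergence, $K_n$ tends locally uniformly to \eqref{Kcrit} in case (a), and to $0$ in case (c). This proves (a) and (c).

\medskip\noindent\emph{Case (b).} Here $\sigma_n<0$ for large $n$. If $\sigma_n\ge-t$ we let $\omega_n>0$ solve
\[
 t\int\frac{d\nu_n(a)}{\max(|a|,r)^2+\omega_n}=1 .
\]
If $\sigma_n<-t$ we use the same equation with $|a|$ in place of $\max(|a|,r)$. Then $\omega_n\ge r^2/4$, because $t\int(a^2+r^2/4)^{-1}d\nu_n\ge\frac45tm_2>1$. In both cases $\omega_n\le t$ and $\omega_n\asymp|\sigma_n|$, so that $\sqrt n\,\omega_n\to\infty$. We put $\kappa_n=\sqrt{\omega_n}/t$.

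By \eqref{gapA} and \eqref{conc}, the function $\omega\mapsto\frac tn\sum_j(a_j^2+\omega)^{-1}$ equals $1+\O_P(1/n)$ at $\omega_n$. Its derivative on $(0,2t]$ is negative and bounded away from zero. So with probability tending to one it equals $1$ at a point $\widehat\omega=\omega_n+\O_P(1/n)$. We take $\lambda=n\widehat\omega/t$. The points in Lemma~\ref{lem:kernel} are then $(n\kappa_ns_j)^2\,\widehat\omega/\omega_n$, and $\widehat\omega/\omega_n\to1$.

Put $q_j=\widehat\omega/(a_j^2+\widehat\omega)\le1$. Then $\sum q_j=\lambda$, and therefore
\[
 \frac{\Pi(u)}{\Pi(1)}=\prod_j\Theta\big(q_j(u-1)\big),\qquad\sum_jq_j^2\ge\frac{\lambda^2}n=\frac{n\widehat\omega^2}{t^2}\to\infty .
\]
In \eqref{Kn} we move the $v$-contour from $\CC$ to $1+\CC$. For $0<u<1$ we cross the pole $v=u$, and the residues contribute exactly $K^{\rm Bes}_\alpha(x,y)$. On the new contour $|u-v|\ge(|u-1|+|v-1|)/2$. By \eqref{phibound} and Lemma~\ref{lem:theta} with $q_*=1$, the remaining double integral tends to $0$ locally uniformly. This proves (b).

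\medskip\noindent\emph{The limiting density.} If $\nu_n\to\nu$ along a subsequence, then the symmetrized distribution of the $s_j$ tends to $\nu^t$. This is the theorem of Dozier and Silverstein \cite{DS} on information-plus-noise matrices, in the case of aspect ratio one. As before, convergence for the $s_j$ implies that the whole sequence $\nu_n$ converges, and then so do $\sigma_n$ and $\gamma_n$. The density $\rho$ is twice that of $\nu^t$, and $x(0)=0$ by symmetry.

If $\sigma<0$, then $I(0)\ge t\lim m_2>1$. The equation for $\omega_n$, together with \eqref{gapA}, gives $\omega_n\to v(0)^2$. Hence $\rho(0)=2v(0)/(\pi t)=\frac2\pi\lim\kappa_n$. If $\sigma\ge0$, then $\nu$ has no mass in $(-r,r)$ by \eqref{gapA}. Thus $H'(0)=\sigma/t$ and $H''(0)=0$, and $\gamma$ is given by \eqref{defgamma} at $u=0$. For $\sigma>0$ we have $I<1$ near $0$, so that $\rho$ vanishes there. For $\sigma=0$ we obtain \eqref{cuberoot} from Lemma~\ref{lem:shape}(b). \qed

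\subsection{Proof of Corollary \ref{cor:cross}}

In case (b) of Theorem~\ref{thm:hard} the variables $n\kappa_ns_1$ are tight and $n^{1/4}\kappa_n\to\infty$, so that $n^{3/4}s_1\to0$ in probability. In case (c) we have $n^{3/4}s_1\to\infty$. Under the assumption of part (a) neither case can occur along a subsequence, so $\tau_n$ is bounded.

In part (b) we have $\tau_n\to-\infty$ for $\theta=0$ and $\tau_n\to+\infty$ for $\theta=1$. Since $\tau_n$ is continuous in $\theta$, for large $n$ there is $\theta_n$ at which $\tau_n=\tau$. Theorem~\ref{thm:hard}(a) applies to this sequence of models.

For part (c) it is enough, by the same argument, to find bounded shifts with $\tau_n\to+\infty$ and bounded shifts with $\tau_n\to-\infty$. If $|z|=2R_1+1$, all singular values of $A_z$ are at least $1$, so that $\sigma_n\ge t(1-t)>0$. Next, cover the disk of radius $2R_1$ by a fixed finite number of disks of radius $r$. For each $n$ one of them, with center $z_n$, contains an eigenvalue of $(A_1+iA_2)/\sqrt2$ with probability bounded away from zero. On that event $D_{z_n}$ has an eigenvalue in $[-r,r]$. By Theorem~\ref{thm:gap}, condition \eqref{gaphyp} must fail for large $n$. Hence $m_2>2/t$, that is, $\sigma_n<-t$. \qed

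\begin{thebibliography}{99}\small

\bibitem{AjEK} O. Ajanki, L. Erd\H{o}s and T. Kr\"uger, Singularities of solutions to quadratic vector equations on the complex upper half-plane, Comm. Pure Appl. Math. 70 (2017), 1672--1705.

\bibitem{AlEK} J. Alt, L. Erd\H{o}s and T. Kr\"uger, The Dyson equation with linear self-energy: spectral bands, edges and cusps, Doc. Math. 25 (2020), 1421--1539.

\bibitem{Bia} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997), 705--718.

\bibitem{BDK} P. Bleher, S. Delvaux and A.B.J. Kuijlaars, Random matrix model with external source and a constrained vector equilibrium problem, Comm. Pure Appl. Math. 64 (2011), 116--160.

\bibitem{BI} P. Bleher and A. Its, Double scaling limit in the random matrix model: the Riemann-Hilbert approach, Comm. Pure Appl. Math. 56 (2003), 433--516.

\bibitem{BK} P. Bleher and A.B.J. Kuijlaars, Large $n$ limit of Gaussian random matrices with external source, part III: double scaling limit, Comm. Math. Phys. 270 (2007), 481--517.

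\bibitem{BoHu} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

\bibitem{Boz} M. Bo\.zejko, Ultracontractivity and strong Sobolev inequality for $q$-Ornstein-Uhlenbeck semigroup, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 2 (1999), 203--220.

\bibitem{BH} E. Br\'ezin and S. Hikami, Universal singularity at the closure of a gap in a random matrix theory, Phys. Rev. E 57 (1998), 4140--4149.

\bibitem{Caf} L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{CP} M. Capitaine and S. P\'ech\'e, Fluctuations at the edges of the spectrum of the full rank deformed GUE, Probab. Theory Related Fields 165 (2016), 117--161.

\bibitem{CEKS} G. Cipolloni, L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder, Cusp universality for random matrices II: the real symmetric case, Pure Appl. Anal. 1 (2019), 615--707.

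\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, Optimal lower bound on the least singular value of the shifted Ginibre ensemble, Probab. Math. Phys. 1 (2020), 101--146.

\bibitem{CK} T. Claeys and A.B.J. Kuijlaars, Universality in unitary random matrix ensembles when the soft edge meets the hard edge, Contemp. Math. 458 (2008), 265--279.

\bibitem{CKLW} T. Claeys, A.B.J. Kuijlaars, K. Liechty and D. Wang, Propagation of singular behavior for Gaussian perturbations of random matrices, Comm. Math. Phys. 362 (2018), 1--54.

\bibitem{DGZ} S. Delvaux, D. Geudens and L. Zhang, Universality and critical behaviour in the chiral two-matrix model, Nonlinearity 26 (2013), 2231--2298.

\bibitem{DV} S. Delvaux and B. Vet\H{o}, The hard edge tacnode process and the hard edge Pearcey process with non-intersecting squared Bessel paths, Random Matrices Theory Appl. 4 (2015), 1550008.

\bibitem{DF} P. Desrosiers and P.J. Forrester, A note on biorthogonal ensembles, J. Approx. Theory 152 (2008), 167--187.

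\bibitem{DS} R.B. Dozier and J.W. Silverstein, On the empirical distribution of eigenvalues of large dimensional information-plus-noise-type matrices, J. Multivariate Anal. 98 (2007), 678--694.

\bibitem{DKM} M. Duits, A.B.J. Kuijlaars and M.Y. Mo, The Hermitian two matrix model with an even quartic potential, Mem. Amer. Math. Soc. 217 (2012), no. 1022.

\bibitem{EHR} L. Erd\H{o}s, J. Henheik and V. Riabov, Cusp universality for correlated random matrices, arXiv:2410.06813.

\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder, Cusp universality for random matrices I: local law and the complex Hermitian case, Comm. Math. Phys. 378 (2020), 1203--1278.

\bibitem{EPRSY} L. Erd\H{o}s, S. P\'ech\'e, J.A. Ram\'{\i}rez, B. Schlein and H.-T. Yau, Bulk universality for Wigner matrices, Comm. Pure Appl. Math. 63 (2010), 895--925.

\bibitem{FG} A. Figalli and A. Guionnet, Universality in several-matrix models via approximate transport maps, Acta Math. 217 (2016), 81--176.

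\bibitem{GHW} A. Guionnet, J. Huang and X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

\bibitem{GMS} A. Guionnet and E. Maurel-Segala, Combinatorial aspects of matrix models, ALEA 1 (2006), 241--279.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, Free diffusions and matrix models with strictly convex interaction, Geom. Funct. Anal. 18 (2009), 1875--1916.

\bibitem{JNPZ} R.A. Janik, M.A. Nowak, G. Papp and I. Zahed, Critical scaling at zero virtuality in QCD, Phys. Lett. B 446 (1999), 9--14.

\bibitem{Jek} D. Jekel, An elementary approach to free entropy theory for convex potentials, Anal. PDE 13 (2020), 2289--2374.

\bibitem{JNP} D. Jekel, E.A. Nikitopoulos and F. Parraud, Asymptotic expansion for transport maps between laws of multimatrix models, arXiv:2604.03213.

\bibitem{KO} W. K\"onig and N. O'Connell, Eigenvalues of the Laguerre process as non-colliding squared Bessel processes, Electron. Comm. Probab. 6 (2001), 107--114.

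\bibitem{KMW1} A.B.J. Kuijlaars, A. Mart\'{\i}nez-Finkelshtein and F. Wielonsky, Non-intersecting squared Bessel paths and multiple orthogonal polynomials for modified Bessel weights, Comm. Math. Phys. 286 (2009), 217--275.

\bibitem{KMW2} A.B.J. Kuijlaars, A. Mart\'{\i}nez-Finkelshtein and F. Wielonsky, Non-intersecting squared Bessel paths: critical time and double scaling limit, Comm. Math. Phys. 308 (2011), 227--279.

\bibitem{Pas} L.A. Pastur, On the spectrum of random matrices, Theoret. Math. Phys. 10 (1972), 67--74.

\bibitem{Pro} C. Procesi, The invariant theory of $n\times n$ matrices, Adv. Math. 19 (1976), 306--381.

\bibitem{Shc} T. Shcherbina, On universality of bulk local regime of the deformed Gaussian unitary ensemble, J. Math. Phys. Anal. Geom. 5 (2009), 396--433.

\bibitem{TW} C.A. Tracy and H. Widom, The Pearcey process, Comm. Math. Phys. 263 (2006), 381--400.

\bibitem{Voi} D. Voiculescu, Limit laws for random matrices and free products, Invent. Math. 104 (1991), 201--220.

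\bibitem{Wang} F.-Y. Wang, Functional inequalities for empty essential spectrum, J. Funct. Anal. 170 (2000), 219--245.

\end{thebibliography}

\end{document}
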